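\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{model}{Model}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\varepsilon}

\title{A Dimension-Free Positivity Principle for Gibbs Measures\\
Based on a Single Gaussian Field}
\author{Claude}
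\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Talagrand's positivity principle makes the overlap of two samples from an
arbitrary measure on the sphere essentially nonnegative, but it does so by
adding Gaussian interactions of every degree, with random coefficients.
Panchenko asked in 2007 whether the linear term alone is enough, at a strength
that depends on neither the measure nor the dimension. This paper answers the
question affirmatively. If any probability measure on the unit ball is tilted by
$\exp(v\,g\cdot z)$, where $g$ is a standard Gaussian vector, then the expected
negative part of the overlap is at most $C(\log\log v/\log v)^{1/4}$ for an
absolute constant $C$. Since a Gaussian Hamiltonian is itself such a tilt, the
covariance overlap of every Gaussian spin glass is asymptotically nonnegative,
at every temperature and with no perturbation. We also show that every
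stochastically stable random overlap structure has nonnegative overlaps, and
that for up to four replicas positivity is the only universal constraint on
their Gram matrix.
\end{abstract}

\section{Introduction}\label{sec_intro}

The overlap of two independent samples from a Gibbs measure, called replicas, is
the basic order parameter of spin glass theory. Its sign matters. Guerra's
interpolation \cite{Guerra} needs the covariance of the Hamiltonian to be a
convex function of the overlap, and for interactions of odd degree this is true
only on the positive half-line. Talagrand \cite{Tal03book,Tal03} removed the
obstacle with his \emph{positivity principle}: after a suitable random
perturbation of the Hamiltonian, negative overlaps become unlikely. The
principle is an ingredient of the proof of the Parisi formula for general mixed
$p$-spin models \cite{Pan14}. However, a perturbation that is negligible for the
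free energy may change the Gibbs measure completely, so the principle gives no
information on the overlaps of the original model.

We study whether the Gaussian disorder already present in a model forces
positivity by itself. Specifically, let $\nu$ be a probability measure on the
closed unit ball of $\RR^d$, and for $x\in\RR^d$ put
\begin{equation}\label{def_G}
 F(x):=\log\int e^{x\cdot z}\,\nu(dz),\qquad
 G_x(dz):=e^{x\cdot z-F(x)}\,\nu(dz).
\end{equation}
Let $g\sim\cN(0,I_d)$ and $v>0$. Given $g$, draw $z^1,z^2,\ldots$ independently
from $G_{vg}$. The quantity of interest is the worst-case negative part of the
overlap,
\begin{equation}\label{def_eps}
 \eps(v):=\sup_{d\ge1}\ \sup_{\nu}\ \EE\,(z^1\cdot z^2)_- ,
\end{equation}
and the problem is to decide whether $\eps(v)\to0$ as $v\to\infty$. Every
centered Gaussian field on a finite set with variances at most $v^2$ can be
written as $v\,g\cdot z$, with $z$ ranging over a subset of a unit ball. The
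problem therefore covers mean-field and short-range spin glasses alike.

\subsection{Existing Literature}\label{sec_literature}

Panchenko \cite[Theorem 1]{Pan07} put Talagrand's principle in an abstract form.
Let $\nu$ be carried by the unit sphere, and tilt it by the exponential of
\begin{equation}\label{eq_pert}
 v\sum_{p\ge1}2^{-p}x_p\sum_{i_1,\ldots,i_p\le d}
 g_{i_1\ldots i_p}z_{i_1}\cdots z_{i_p},
\end{equation}
where the $x_p$ are uniform on $[0,1]$, the $g_{i_1\ldots i_p}$ are standard
Gaussian, and all are independent. Then for every $\eta>0$ there is a $v$, not
depending on $\nu$ or $d$, for which $\PP(z^1\cdot z^2\le-\eta)\le\eta$. The
proof rests on the Ghirlanda--Guerra identities \cite{GG}. The term of degree
$p$ in \eqref{eq_pert} gives the identity for the $p$th power of the overlap,
and powers of unbounded degree are used to approximate the indicator of
$[-1,-\eta]$.

In the same paper \cite[Section 1, General remark (i)]{Pan07}, Panchenko asked
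whether the conclusion still holds when \eqref{eq_pert} is replaced by
$v\,g\cdot z$. He noted that even a version with $v=o(\sqrt d)$ would suffice
for the application to Guerra's bound. The scale $\sqrt d$ is where the
elementary argument stops. Indeed, Gaussian integration by parts gives
\[
 \EE|z^1-z^2|^2=\frac2v\,\EE\,[g\cdot\nabla F(vg)]\le\frac{2\sqrt d}{v},
\]
so for $v\gg\sqrt d$ the two replicas nearly coincide. We are not aware of an
earlier answer to either version of the question.

Without a perturbation, positivity has been proved for particular models.
Generic mixed $p$-spin models contain enough interactions to satisfy all the
Ghirlanda--Guerra identities \cite{PanBook}. Talagrand
\cite[Section 14.10]{Tal11} treated even mixtures of Ising spins in an external
field. Chen \cite[Theorems 7 and 8]{Chen} allowed odd interactions, assuming
that the covariance is convex on $[-1,1]$ and satisfies a monotonicity
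condition. These two results give exponentially small probabilities, and are
thus stronger than ours for the models they cover. Subag \cite{Subag} described
the Gibbs measure of pure spherical models at low enough temperature, and Aronow
and Lopatto \cite{AL} recently studied the overlap structure of mixed even
models. All of these works use the mean-field form of the Hamiltonian.

A different line of work starts from stochastic stability, that is, invariance
of the overlap distribution under a Gaussian tilt \cite{AC98}. Arguin and
Aizenman \cite{AA} derived a hierarchical structure from stability under fields
of infinitely many degrees, when the overlap takes finitely many values. Under
the linear field alone, Arguin and Chatterjee \cite{AC13} showed that the
support is either one vector or infinite-dimensional, and that ultrametricity
can fail.

\subsection{Our Contributions}\label{sec_contributions}

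\subsubsection{Positivity under a Linear Gaussian Field}
Our main result, Theorem \ref{thm_main}, is the bound
\[
 \eps(v)\le C\left(\frac{\log\log v}{\log v}\right)^{1/4},\qquad v\ge3 .
\]
By Markov's inequality it answers Panchenko's question in its strong form, with
$v$ independent of $\nu$ and $d$. The proof does not use the Ghirlanda--Guerra
identities. It uses the fact that the free energy $F$ is convex and
concentrated. Subtracting from the field the drift that one replica induces in
it cannot change $F$ much. By convexity, this drift has an almost nonnegative
inner product with every other replica. We then write the replica as a sum of
such drifts and a remainder that two replicas almost share.

\subsubsection{Positivity in Unperturbed Models}
Corollary \ref{cor_model} shows that the normalized covariance between two
replicas is asymptotically nonnegative for every Gaussian part of a Hamiltonian
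whose variance diverges. The rest of the Hamiltonian is arbitrary, provided it
is independent of this part. No convexity, symmetry or averaging over the
temperature is required. Examples include all Ising and spherical mixed $p$-spin
models with an odd interaction, and the Edwards--Anderson model on any graph.
Corollary \ref{cor_stable} shows that stochastic stability under the linear
field implies exact nonnegativity.

\subsubsection{The Universal Constraints on at Most Four Replicas}
Theorem \ref{thm_gram} is a converse. Every Gram matrix of vectors in the unit
ball with nonnegative coordinates occurs with non-vanishing probability in some
model. For $n\le4$ this determines exactly which Gram matrices of $n$ replicas
can occur as $v\to\infty$.

\medskip
Section \ref{sec_method} constructs the decomposition of the overlap. Section
\ref{sec_theory} states the estimates and the main theorems, and Section
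\ref{sec_app} applies them to spin glasses. Appendix \ref{app_proofs} contains
the proofs.

\paragraph{Notation.} We write $[n]:=\{1,\ldots,n\}$, $x_+:=\max\{x,0\}$ and
$x_-:=\max\{-x,0\}$. The Euclidean norm is $|\cdot|$, and $e_1,\ldots,e_d$ is
the standard basis of $\RR^d$. Superscripts on $z$ label replicas. The symbols
$\PP$ and $\EE$ refer to the field and the replicas jointly. The relative
entropy of $\pi$ with respect to $\pi'$ is $\KL(\pi\,\|\,\pi')$. The letters $c$
and $C$ denote positive absolute constants.

\section{Methodology}\label{sec_method}

Fix $d$, $\nu$ and $v$, and set $T:=v^2$. The gradient and Hessian of $F$ at $x$
are the mean and covariance of $G_x$. Hence
\begin{equation}\label{eq_F}
 F\text{ is convex},\qquad |\nabla F|\le1,\qquad 0\le\Delta F\le1 .
\end{equation}
The construction has two integer parameters $J,K\ge1$, and we assume throughout
that
\begin{equation}\label{cond_K}
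 (K+1)^K\le T .
\end{equation}

\paragraph{The Field Seen from One Replica.}
Let $(B_r)_{0\le r\le T}$ be a standard Brownian motion in $\RR^d$, so that
$X:=B_T$ has the law of $vg$. Given the whole path, draw $z^1,z^2$ independently
from $G_X$. Define
\begin{equation}\label{def_V}
 \cG_r:=\sigma\bigl(z^1,(B_q)_{q\le r}\bigr),\qquad
 m_r:=\EE[z^2\mid\cG_r],\qquad V_r:=z^1-m_r .
\end{equation}
Lemma \ref{lem_drift} shows that $V_r$ is a function of $(B_r,z^1)$, and that
\begin{equation}\label{def_W}
 W_r:=B_r-\int_0^rV_q\,dq
\end{equation}
is a Brownian motion in the filtration $(\cG_r)$. Thus $V$ is the drift that the
field acquires once $z^1$ is known. It is the F\"ollmer drift
\cite{Follmer,Lehec} of the conditional law of $X$.

\paragraph{Choice of a Time Window.}
We need an interval on which $V$ is nearly constant, and which is much longer
than its distance to $T$. We find it by a pigeonhole argument of the kind
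familiar from pinning lemmas \cite{Montanari}. Put $t_k:=T-(K+1)^k$ for
$0\le k\le K$. These times are nonnegative by \eqref{cond_K}. The martingale $m$
has orthogonal increments and stays in the unit ball, so
\[
 \sum_{k=0}^{K-1}\EE|m_{t_k}-m_{t_{k+1}}|^2\le1 .
\]
Fix an index $k$ whose term is at most $1/K$, and set
\[
 s:=t_{k+1},\qquad t:=t_k,\qquad \ell:=t-s,\qquad \tau:=T-t,\qquad Y:=B_t .
\]
The times $s$ and $t$ are deterministic. Using orthogonality of increments once
more, we have
\begin{equation}\label{eq_window}
 \tau\ge1,\qquad \ell=K\tau,\qquad
 \EE|V_t-V_r|^2\le\frac1K\quad\text{for all }r\in[s,t].
\end{equation}

\paragraph{The Replica Operator.}
Let $\cH$ be the Hilbert space of $\RR^d$-valued functions $\varphi(y,z)$ that
are square integrable under the law of $(Y,z^1)$, with
$\langle\varphi,\psi\rangle:=\EE[\varphi(Y,z^1)\cdot\psi(Y,z^1)]$. Define
\begin{equation}\label{def_P}
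 (P\varphi)(Y,z^1):=\EE\bigl[\varphi(Y,z^2)\mid Y,z^1\bigr].
\end{equation}
Since $(Y,z^2)$ has the same law as $(Y,z^1)$, the operator $P$ is a contraction
on $\cH$. By conditional independence of the replicas,
\[
 \langle\varphi,P\psi\rangle
 =\EE\left[\int\varphi(Y,z)\,G_X(dz)\cdot\int\psi(Y,z)\,G_X(dz)\right].
\]
Therefore $P$ is self-adjoint, with spectrum in $[0,1]$.

\paragraph{Decomposition of the Overlap.}
Let $a(y,z):=z$, and define
\begin{equation}\label{def_uw}
 u:=(I-P)a,\qquad \bar u:=\frac1J\sum_{j=0}^{J-1}P^ju,\qquad w:=P^Ja .
\end{equation}
Because $m_t$ is a function of $(Y,z^1)$, we have $m_t=(Pa)(Y,z^1)$, and so
\begin{equation}\label{eq_uV}
 u(Y,z^1)=V_t .
\end{equation}
The sum in \eqref{def_uw} telescopes, giving $a=J\bar u+w$. Applying this
identity first to $z^1$ and then to $z^2$ yields
\begin{equation}\label{eq_decomp}
 z^1\cdot z^2
 =J\,\bar u(Y,z^1)\cdot z^2
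 +J\,\bar u(Y,z^2)\cdot w(Y,z^1)
 +w(Y,z^1)\cdot w(Y,z^2).
\end{equation}
The first two terms will be controlled through the functional
\begin{equation}\label{def_D}
 \cD(\varphi):=\EE\bigl[F\bigl(Y-\ell\varphi(Y,z^1)\bigr)-F(Y)\bigr]_+ ,
\end{equation}
which measures how much the free energy rises when the field is moved against
$\varphi$.

\section{Theoretical Guarantees}\label{sec_theory}

Section \ref{sec_pos} bounds the terms of \eqref{eq_decomp} and states the
positivity principle. Section \ref{sec_gram} examines whether any further
constraint holds in the same generality.

\subsection{The Dimension-Free Positivity Principle}\label{sec_pos}

For a function $\varphi$ of size one, the Lipschitz bound gives only
$\cD(\varphi)\le\ell$. The drift and its averages do much better.

\begin{proposition}\label{prop_descent}
Under \eqref{cond_K}, one has $\cD(\bar u)\le\cD(u)\le3\ell/\sqrt K$.
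\end{proposition}

If a second replica had a negative inner product with $\varphi$, then moving the
field by $-\ell\varphi$ would raise its energy by an amount of order $\ell$. The
entropy cost of producing that replica from $G_Y$ is only of order
$\tau=\ell/K$, so the free energy would have to rise. The next proposition makes
this precise.

\begin{proposition}\label{prop_inner}
Under \eqref{cond_K}, every $\varphi\in\cH$ satisfies
\[
 \EE\bigl(\varphi(Y,z^1)\cdot z^2\bigr)_-\le\frac{\cD(\varphi)}{\ell}+\frac2K,
 \qquad
 \EE\bigl(\varphi(Y,z^2)\cdot w(Y,z^1)\bigr)_-
 \le\frac{\cD(\varphi)}{\ell}+\frac1K .
\]
\end{proposition}

The last term of \eqref{eq_decomp} is almost nonnegative because $J$
applications of $P$ bring $w(Y,z^1)$ close to $w(Y,z^2)$. Balancing the errors
gives the main result.

\begin{theorem}[Positivity Principle]\label{thm_main}
Let $J\ge1$ be an integer and suppose that $v^2\ge(J^4+1)^{J^4}$. Then, for
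every $d$ and every probability measure $\nu$ on the unit ball of $\RR^d$,
\[
 \EE\,(z^1\cdot z^2)_-\le\frac{11}{J}.
\]
Consequently, $\eps(v)\le C(\log\log v/\log v)^{1/4}$ for all $v\ge3$.
\end{theorem}

For $\eta\in(0,1)$, take $J=\lceil11/\eta^2\rceil$. Then
$\PP(z^1\cdot z^2\le-\eta)\le\eta$ for all $v$ above a threshold that depends
only on $\eta$. This is the statement proposed in \cite{Pan07}.

\begin{remark}[The Rate of Convergence]\label{rem_rate}
For $\nu=(\delta_{e_1}+\delta_{-e_1})/2$,
\[
 \PP(z^1\cdot z^2=-1)=\EE\,\frac{1}{2\cosh^2(vg_1)}\ge\frac{c}{1+v}.
\]
Hence the condition $v\to\infty$ is necessary, and no exponential bound holds in
this generality. We do not know the true order of $\eps(v)$ between $1/v$ and
the bound of Theorem \ref{thm_main}.
\end{remark}

\subsection{Attainable Gram Matrices}\label{sec_gram}

\begin{definition}\label{def_attain}
A symmetric $n\times n$ matrix $Q$ is \emph{attainable} if there is a sequence
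of triples $(d,\nu,v)$ with $v\to\infty$ along which, for every $\eta>0$,
\[
 \liminf\ \PP\Bigl(\max_{k,k'\in[n]}|z^k\cdot z^{k'}-Q_{kk'}|\le\eta\Bigr)>0 .
\]
\end{definition}

A matrix is \emph{doubly nonnegative} if it is positive semi-definite with
nonnegative entries. It is \emph{completely positive} if it is the Gram matrix
of vectors in $[0,\infty)^m$ for some $m$. By a theorem of Maxfield and Minc
\cite{MM}, the two classes coincide for $n\le4$.

\begin{theorem}[Attainable Gram Matrices]\label{thm_gram}
Every attainable matrix is doubly nonnegative, with diagonal entries at most
one. Every completely positive matrix with diagonal entries at most one is
attainable. In particular, for $n\le4$ the attainable matrices are exactly the
doubly nonnegative matrices with diagonal entries at most one.
\end{theorem}

If $Q$ has unit diagonal, our construction is carried by the unit sphere. It is
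built from the random energy model \cite{Derrida}. Related constructions are
known to violate ultrametricity; see \cite{BK,AC13}. The vectors $e_1$, $e_2$
and $(e_1+e_2)/\sqrt2$ show that even the triangle inequality for squared
distances can fail. For $n\ge5$ we leave open whether every attainable matrix is
completely positive.

\section{Applications to Spin Glasses}\label{sec_app}

\subsection{Hamiltonians with a Gaussian Part}

\begin{model}\label{model_gauss}
Let $(\Sigma,\mu)$ be a measure space, and let $\Phi:\Sigma\to\RR^d$ be
measurable with $|\Phi|\le1$. The Hamiltonian is
\[
 H(\sigma)=H_0(\sigma)+v\,g\cdot\Phi(\sigma),
\]
where $H_0$ is any random function that is independent of $g$ and satisfies
$0<\int e^{H_0}d\mu<\infty$ almost surely. Given $H$, the replicas
$\sigma^1,\sigma^2$ are independent, with law proportional to $e^Hd\mu$.
\end{model}

\begin{corollary}\label{cor_model}
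Under Model \ref{model_gauss}, for every $\eta>0$,
\[
 \PP\bigl(\Phi(\sigma^1)\cdot\Phi(\sigma^2)\le-\eta\bigr)\le\eps(v)/\eta .
\]
\end{corollary}

In the following examples, $\sigma\in\RR^N$ satisfies $|\sigma|^2\le N$, and
$R_{12}:=\sigma^1\cdot\sigma^2/N$.

\paragraph{Mixed $p$-Spin Models.}
Suppose that $H$ contains the term
$\beta_pN^{-(p-1)/2}\sum g_{i_1\ldots i_p}\sigma_{i_1}\cdots\sigma_{i_p}$ for
some odd $p$ and some $\beta_p>0$. Taking
$\Phi(\sigma)=(\sigma/\sqrt N)^{\otimes p}$ gives
\[
 \PP(R_{12}\le-\eta)\le\eta^{-p}\,\eps(\beta_p\sqrt N)\longrightarrow0 .
\]
This holds for Ising, spherical or any other reference measure, in any external
field. It includes the pure odd $p$-spin models at every temperature.

\paragraph{The Edwards--Anderson Model.}
Let $H(\sigma)=\beta\sum_{ij\in E}g_{ij}\sigma_i\sigma_j$ on $\{-1,1\}^N$, where
$E$ is the edge set of an arbitrary graph. Here $v=\beta\sqrt{|E|}$. The link
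overlap $|E|^{-1}\sum_{ij\in E}\sigma^1_i\sigma^1_j\sigma^2_i\sigma^2_j$ is
therefore asymptotically nonnegative whenever $\beta^2|E|\to\infty$.

\paragraph{Weak Random Fields.}
Add an independent field $h_N\sum_ig_i\sigma_i$ to any Hamiltonian, whether
Gaussian, diluted or deterministic. If $h_N\sqrt N\to\infty$, then
$\PP(R_{12}\le-\eta)\to0$. By Remark \ref{rem_rate}, applied to two opposite
configurations, the threshold $N^{-1/2}$ is optimal.

\subsection{Stochastically Stable Overlap Structures}

Let $\mu$ be a random probability measure on the unit ball of $\ell^2$. Let
$g(z)=\sum_ig_iz_i$, where the $g_i$ are independent standard Gaussian variables
that are independent of $\mu$. For $\lambda>0$, let $\mu_\lambda$ be the
probability measure proportional to
\[
 \exp\bigl(\lambda g(z)-\lambda^2|z|^2/2\bigr)\,\mu(dz).
\]
Following \cite[Definition 1.5]{AC13}, $\mu$ is \emph{stochastically stable} if,
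for every $\lambda>0$, the overlaps of distinct replicas have the same joint law
under $\mu_\lambda$ as under $\mu$.

\begin{corollary}\label{cor_stable}
If $\mu$ is stochastically stable, then
$\mu^{\otimes2}\{z^1\cdot z^2<0\}=0$ almost surely.
\end{corollary}

\appendix

\section{Proofs}\label{app_proofs}

\subsection{Two Basic Lemmas}

The first lemma identifies the drift of the field given one replica.

\begin{lemma}\label{lem_drift}
For $|z|\le1$, let $f_z(x):=e^{x\cdot z-F(x)}$ and
$h_z(r,y):=\EE f_z(y+B_{T-r})$. Then, for each $r\in[0,T]$, almost surely
\[
 V_r=\nabla_y\log h_{z^1}(r,B_r).
\]
With this continuous version of $V$, the process $W$ in \eqref{def_W} is a
standard Brownian motion in the filtration $(\cG_r)$.
\end{lemma}

\begin{proof}
The pair $(z^1,B)$ has density $f_z(B_T)$ with respect to the product of $\nu$
and Wiener measure. Given $z^1=z$, the path therefore has density
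$f_z(B_T)/h_z(0,0)$ with respect to Wiener measure.

By \eqref{eq_F} and $F(0)=0$, we have $0<f_z(x)\le e^{2|x|}$. Also
$\nabla f_z=(z-\nabla F)f_z$. We may thus differentiate under the expectation,
and obtain
\begin{equation}\label{eq_score}
 \nabla_y\log h_z(r,y)
 =z-\frac{\EE\bigl[(f_z\nabla F)(y+B_{T-r})\bigr]}{\EE f_z(y+B_{T-r})}.
\end{equation}
By Bayes' formula and the Markov property, the fraction evaluated at
$(z,y)=(z^1,B_r)$ equals $\EE[\nabla F(X)\mid\cG_r]$. This is $m_r$, because
$\EE[z^2\mid B,z^1]=\nabla F(X)$. The first claim follows.

The function $h_z$ solves the backward heat equation. By It\^o's formula under
Wiener measure, $h_z(r,B_r)/h_z(0,0)$ is the stochastic exponential of
$\int_0^r\nabla_y\log h_z(q,B_q)\cdot dB_q$. The integrand is bounded by $2$, by
\eqref{eq_score}. Girsanov's theorem shows that, given $z^1=z$, the process $W$
is a standard Brownian motion in the filtration of $B$. As this holds for every
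$z$, the second claim follows.
\end{proof}

The second lemma says that $P$ does not increase convex functionals.

\begin{lemma}\label{lem_jensen}
Let $\Psi:\RR^d\times\RR^d\to[0,\infty]$ be measurable, and convex and lower
semi-continuous in its second argument. Then, for every $\varphi\in\cH$,
\[
 \EE\,\Psi\bigl(Y,(P\varphi)(Y,z^1)\bigr)
 \le\EE\,\Psi\bigl(Y,\varphi(Y,z^1)\bigr).
\]
\end{lemma}

\begin{proof}
Jensen's inequality for the conditional law of $z^2$ given $(Y,z^1)$ bounds the
left side by $\EE\,\Psi(Y,\varphi(Y,z^2))$. The pairs $(Y,z^2)$ and $(Y,z^1)$
have the same law.
\end{proof}

\subsection{Proof of Proposition \ref{prop_descent}: Moving the Field against
the Drift}

\begin{proof}
Define
\[
 Y':=Y-\int_s^tV_r\,dr=B_s+(W_t-W_s).
\]
By Lemma \ref{lem_drift}, $W_t-W_s$ has law $\cN(0,\ell I_d)$ and is independent
of $B_s$. Conditionally on $B_s$ alone, both $Y$ and $Y'$ thus have law
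$\cN(B_s,\ell I_d)$. Hence $F(Y)$ and $F(Y')$ have the same conditional mean. By
the Gaussian Poincar\'e inequality and $|\nabla F|\le1$, each has conditional
variance at most $\ell$. It follows that
\[
 \EE|F(Y')-F(Y)|\le2\sqrt\ell .
\]
On the other hand, \eqref{eq_window} gives
\[
 \EE|F(Y-\ell V_t)-F(Y')|\le\int_s^t\EE|V_t-V_r|\,dr\le\frac{\ell}{\sqrt K}.
\]
By \eqref{eq_uV} and $\ell\ge K$, the two bounds imply
\[
 \cD(u)\le2\sqrt\ell+\frac{\ell}{\sqrt K}\le\frac{3\ell}{\sqrt K}.
\]
The function $\Psi(y,p):=[F(y-\ell p)-F(y)]_+$ is continuous, and convex in $p$.
Lemma \ref{lem_jensen} therefore gives $\cD(P^ju)\le\cD(u)$ for all $j$. Since
$\cD$ is convex, $\cD(\bar u)\le\cD(u)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_inner}: From Free Energy to Inner
Products}

\begin{proof}
We bound the relative entropy of $G_X$ with respect to $G_Y$ in Step 1, and
deduce the two inequalities in Steps 2 and 3.

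\paragraph{Step 1.} By \eqref{def_G},
\begin{equation}\label{eq_bregman}
 \KL(G_x\,\|\,G_y)=\nabla F(x)\cdot(x-y)-F(x)+F(y).
\end{equation}
The increment $X-Y$ has law $\cN(0,\tau I_d)$ and is independent of $Y$.
Jensen's inequality gives $\EE F(X)\ge\EE F(Y)$. Gaussian integration by parts
and \eqref{eq_F} then yield
\begin{equation}\label{eq_entropy}
 \EE\,\KL(G_X\,\|\,G_Y)\le\EE[\nabla F(X)\cdot(X-Y)]
 =\tau\,\EE\,\Delta F(X)\le\tau .
\end{equation}

\paragraph{Step 2.} For a bounded function $f$, the entropy inequality reads
$\int f\,d\pi\le\KL(\pi\,\|\,\pi')+\log\int e^f d\pi'$. Apply it to
$f(z)=(U\cdot z)_-$, and note that $e^{f(z)}\le1+e^{-U\cdot z}$. For all
$x,y,U\in\RR^d$ we get
\begin{align*}
 \int(U\cdot z)_-\,G_x(dz)
 &\le\KL(G_x\,\|\,G_y)+\log\bigl(1+e^{F(y-U)-F(y)}\bigr)\\
 &\le\KL(G_x\,\|\,G_y)+\log2+[F(y-U)-F(y)]_+ .
\end{align*}
Substitute $(x,y,U)=(X,Y,\ell\varphi(Y,z^1))$ and take expectations. Given
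$(B,z^1)$, the replica $z^2$ has law $G_X$. Hence, by \eqref{eq_entropy},
\[
 \ell\,\EE\bigl(\varphi(Y,z^1)\cdot z^2\bigr)_-\le\tau+\log2+\cD(\varphi).
\]
Since $\tau\ge1$ and $\ell=K\tau$, this proves the first inequality.

\paragraph{Step 3.} Define
\[
 \Lambda(y,p):=\sup_{U\in\RR^d}\bigl\{-U\cdot p-F(y-U)+F(y)\bigr\}.
\]
This function is nonnegative, jointly lower semi-continuous, and convex in $p$.
From its definition and nonnegativity,
\begin{equation}\label{eq_fenchel}
 (U\cdot p)_-\le\Lambda(y,p)+[F(y-U)-F(y)]_+\qquad\text{for all }y,p,U .
\end{equation}
When $p=\nabla F(x)$, the concave function under the supremum has a critical
point at $U=y-x$. By \eqref{eq_bregman}, therefore,
$\Lambda(y,\nabla F(x))=\KL(G_x\,\|\,G_y)$.

Now $(Pa)(Y,z^1)=\EE[\nabla F(X)\mid Y,z^1]$. Apply Lemma \ref{lem_jensen}
$J-1$ times, then the conditional Jensen inequality, and then
\eqref{eq_entropy}. This gives
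\[
 \EE\,\Lambda\bigl(Y,w(Y,z^1)\bigr)
 \le\EE\,\Lambda\bigl(Y,(Pa)(Y,z^1)\bigr)
 \le\EE\,\Lambda\bigl(Y,\nabla F(X)\bigr)\le\tau .
\]
Finally, use \eqref{eq_fenchel} with $y=Y$, $p=w(Y,z^1)$ and
$U=\ell\varphi(Y,z^2)$. Since $(Y,z^2)$ has the law of $(Y,z^1)$,
\[
 \ell\,\EE\bigl(\varphi(Y,z^2)\cdot w(Y,z^1)\bigr)_-\le\tau+\cD(\varphi),
\]
which is the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}: The Positivity Principle}

\begin{proof}
Take $K=J^4$, so that \eqref{cond_K} holds. Apply Proposition \ref{prop_inner}
with $\varphi=\bar u$, together with Proposition \ref{prop_descent}. The
expected negative parts of the first two terms of \eqref{eq_decomp} then sum to
at most
\begin{equation}\label{eq_two}
 J\left(\frac{6}{\sqrt K}+\frac3K\right)=\frac6J+\frac3{J^3}.
\end{equation}
For the third term, we use $(p\cdot q)_-\le|p-q|^2/4$. By the definition of $P$,
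the spectral theorem and $\langle a,a\rangle\le1$,
\begin{align*}
 \EE|w(Y,z^1)-w(Y,z^2)|^2
 &=2\langle w,(I-P)w\rangle=2\langle a,P^{2J}(I-P)a\rangle\\
 &\le2\max_{0\le\lambda\le1}\lambda^{2J}(1-\lambda)\le\frac2{2J+1}\le\frac1J .
\end{align*}
Combining this with \eqref{eq_two} gives
\[
 \EE\,(z^1\cdot z^2)_-\le\frac6J+\frac3{J^3}+\frac1{4J}\le\frac{11}J .
\]

For $v\ge3$, let $J\ge1$ be the largest integer satisfying the hypothesis. Then
$L:=(J+1)^4$ satisfies $L\log(L+1)>2\log v$. Hence
$L\ge c\log v/\log\log v$. Since $J\ge L^{1/4}/2$, the bound on $\eps(v)$
follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm_gram}: Attainable Gram Matrices}

\begin{proof}
An attainable matrix $Q$ is a limit of Gram matrices of vectors in a unit ball.
It is thus positive semi-definite, with diagonal entries in $[0,1]$. Suppose
that $Q_{kk'}=-2\eta<0$ for some $k\ne k'$. Then the probability in Definition
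\ref{def_attain} is at most $\eps(v)/\eta$, which tends to zero by Theorem
\ref{thm_main}. This contradiction proves the first claim.

For the second claim, write $Q_{kk'}=q^k\cdot q^{k'}$ with $q^k\in[0,\infty)^m$
and $|q^k|\le1$. We construct the model in Step 1, find an event of
non-vanishing probability in Step 2, and bound the Gibbs weights on that event
in Step 3.

\paragraph{Step 1.} Let $S_k\subseteq[m]$ be the support of $q^k$. Fix $A\ge2$
such that $Aq^k_i\ge2$ for all $k\in[n]$ and $i\in S_k$. Let $\phi$ be the
standard normal density, and for $b\to\infty$ set
\[
 d:=\lceil b/\phi(b)\rceil,\qquad v:=Ab .
\]
For $k\in[n]$ and each injection $\pi:S_k\to[d]$, define
$z(k,\pi):=\sum_{i\in S_k}q^k_ie_{\pi(i)}$. Let $\nu$ be the probability measure
proportional to
\[
 \sum_{k,\pi}\exp\Bigl(-vb\sum_{i\in S_k}q^k_i\Bigr)\,\delta_{z(k,\pi)} .
\]
Put $y_j:=b(g_j-b)$ for $j\in[d]$. Then $G_{vg}$ is proportional to
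$\sum_{k,\pi}\omega(k,\pi)\,\delta_{z(k,\pi)}$, where
\[
 \omega(k,\pi):=\prod_{i\in S_k}\exp\bigl(Aq^k_i\,y_{\pi(i)}\bigr).
\]

\paragraph{Step 2.} The $y_j$ are independent, with density
$b^{-1}\phi(b)\exp(-y-y^2/(2b^2))$. Since $d\phi(b)/b\to1$, dominated
convergence gives
\[
 d\,\PP(0\le y_1\le1)\to1-e^{-1},\qquad d\,\PP(y_1\ge0)\to1,\qquad
 d\,\EE\bigl[e^{2y_1}\mathbf 1\{y_1<0\}\bigr]\to1 .
\]
Let $\cE$ be the event that exactly $m$ of the $y_j$ are nonnegative, that these
lie in $[0,1]$, and that $\sum_{j:y_j<0}e^{2y_j}\le6$. For a given set of $d-m$
indices, the probability that all the corresponding $y_j$ are negative tends to
$e^{-1}$. By Markov's inequality, the sum of $e^{2y_j}\mathbf 1\{y_j<0\}$ over
this set exceeds $6$ with probability at most $1/6+o(1)$. Summing over the
$\binom dm$ choices of the set yields
\[
 \liminf_{b\to\infty}\PP(\cE)
 \ge\frac{(1-e^{-1})^m}{m!}\left(\frac1e-\frac16\right)>0 .
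\]

\paragraph{Step 3.} On $\cE$, we have $\sum_je^{\alpha y_j}\le M:=me^A+6$ for
every $\alpha\in[2,A]$. Dropping the requirement that $\pi$ be injective, we
find that
\[
 \sum_{k,\pi}\omega(k,\pi)\le nM^m .
\]
Let $j_1<\cdots<j_m$ be the indices with $y_j\ge0$, and put $\pi_k(i):=j_i$ for
$i\in S_k$. Then $\omega(k,\pi_k)\ge1$. So, given any $g$ in $\cE$, the
probability that $z^k=z(k,\pi_k)$ for all $k\in[n]$ is at least $(nM^m)^{-n}$.
These vectors have Gram matrix $Q$, and the bound does not depend on $b$. Hence
$Q$ is attainable.

The last claim follows from the first two and the theorem of Maxfield and Minc.
\end{proof}

\subsection{Proofs of Corollaries \ref{cor_model} and \ref{cor_stable}}

\begin{proof}[Proof of Corollary \ref{cor_model}]
Condition on $H_0$. Let $\nu$ be the image under $\Phi$ of the probability
measure proportional to $e^{H_0}d\mu$. Given $g$, the vectors $\Phi(\sigma^1)$
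and $\Phi(\sigma^2)$ are independent with law $G_{vg}$. Apply \eqref{def_eps}
and Markov's inequality, and average over $H_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_stable}]
We first extend \eqref{def_eps} to a probability measure $\nu$ on the unit ball
of $\ell^2$. Let $\Pi_d$ be the projection onto the first $d$ coordinates. Let
$G^{(d)}$ and $G$ be the normalized tilts of $\nu$ by $e^{vg(\Pi_dz)}$ and
$e^{vg(z)}$, respectively. Applying \eqref{def_eps} to the image of $\nu$ under
$\Pi_d$ gives
\[
 \EE\iint(\Pi_dz^1\cdot\Pi_dz^2)_-\,G^{(d)}(dz^1)\,G^{(d)}(dz^2)\le\eps(v).
\]
Under $\PP\otimes\nu$, the functions $e^{vg(\Pi_dz)}$ are bounded in $L^2$ and
converge in probability to $e^{vg(z)}$, so they converge in $L^1$. Hence
$G^{(d)}\to G$ in total variation, in probability. The integrand above is
bounded by one and converges pointwise. Letting $d\to\infty$, we obtain
\[
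 \EE\iint(z^1\cdot z^2)_-\,G(dz^1)\,G(dz^2)\le\eps(v).
\]

Now condition on $\mu$, and apply this bound with $v=\lambda$ and with $\nu$
proportional to $e^{-\lambda^2|z|^2/2}\mu(dz)$. Then $G=\mu_\lambda$, and
stochastic stability gives
\[
 \EE\int(z^1\cdot z^2)_-\,d\mu^{\otimes2}
 =\EE\int(z^1\cdot z^2)_-\,d\mu_\lambda^{\otimes2}\le\eps(\lambda).
\]
The right side tends to zero as $\lambda\to\infty$, by Theorem \ref{thm_main}.
\end{proof}

\end{document}
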